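\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand\Alg{\mbox{\normalfont\scshape Alg}}
\newcommand\Opt{\mbox{\normalfont\scshape Opt}}
\newcommand\WFA{\mathrm{WFA}}
\newcommand\cost{\mathrm{cost}}
\newcommand\MM{\mathbb{M}}
\newcommand\XX{\mathbb{X}}
\newcommand\YY{\mathbb{Y}}
\newcommand\OO{\mathcal{O}}
\newcommand\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title{A short proof that the generalized work function algorithm is competitive for the generalized 2-server problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the generalized 2-server problem, two servers move in separate metric spaces. Each request names a point in both spaces, and one of the servers has to go to its point before the next request is revealed. Sitters proved that the generalized work function algorithm $\WFA_\lambda$ is constant competitive for this problem for every $0<\lambda<1$. We give a much shorter proof. It treats all metric spaces at once and yields the explicit ratio $\lambda^{-1}(14/(1-\lambda))^7$. The number of servers enters in only one lemma, a pigeonhole argument on seven paths.

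In a separate section we replace that lemma and show that $\WFA_\lambda$ is constant competitive for every fixed number of servers.
\end{abstract}

\section{Introduction}

The work function algorithm chooses each move by balancing the length of the move against the offline cost of ending up at its destination. In the generalized version, $\WFA_\lambda$, the length of the move is discounted by a factor $\lambda$. The algorithm is easy to state, but its analysis usually depends on a potential function tailored to the geometry of the problem. Here we analyze it with a potential that involves no geometry.

An online algorithm is \emph{$c$-competitive} if its cost $\Alg$ and the optimal offline cost $\Opt$ satisfy $\Alg\le c\cdot\Opt+c_0$ on all request sequences, for some constant $c_0$. All our bounds have $c_0=0$.

The \emph{generalized 2-server problem} has one server in a metric space $\XX$ and one in a metric space $\YY$. At time $t=1,\dots,T$ a pair $(x_t,y_t)$ is revealed, and the algorithm must have the $\XX$-server at $x_t$ or the $\YY$-server at $y_t$. It pays the total distance traveled. For $\XX=\YY=\mathbb{R}$ this is the \textsc{cnn} problem. The \emph{generalized $k$-server problem} is defined in the same way with $k$ spaces.

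Koutsoupias and Taylor~\cite{KT} conjectured that $\WFA_\lambda$ is constant competitive for two servers. The first competitive algorithms, designed for the purpose, are due to Sitters, Stougie and de Paepe~\cite{SSP} and Sitters and Stougie~\cite{SS}. Sitters~\cite{Sit} then proved the conjecture for all $0<\lambda<1$. He settles the \textsc{cnn} problem in 21 lemmas, with a potential that combines two minimizations over triples of configurations. For general spaces he enlarges the metric space, changes the potential and revisits the lemmas. No value of the ratio is given. We know of no other proof of this theorem, and the main purpose of this paper is to give a short one (Theorem~\ref{th:two}).

\subsection{Known competitive ratios}

No deterministic algorithm for the \textsc{cnn} problem has a ratio below $6+\sqrt{17}$~\cite{KT}, and $\WFA_1$ is not competitive for it~\cite{Sit}. For the classical $k$-server problem, $\WFA_1$ is $(2k-1)$-competitive~\cite{KP}, and a recent preprint of Coester, Koutsoupias and Zbysi\'nski~\cite{CKZ} lowers this to $k$. The generalized $k$-server problem has an $O(k2^k)$-competitive algorithm on uniform metrics~\cite{BEKN}, while on weighted uniform metrics the deterministic ratio is doubly exponential in $k$~\cite{BEK,BEKN}. Hwang~\cite{Hw} treats randomized algorithms for both cases, and notes that on general metrics competitive algorithms are known only for $k=2$. Sitters~\cite{Sit} posed the case $k\ge3$ as an open problem. Theorem~\ref{th:k} answers it.

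\subsection{Metrical service systems and the algorithm $\WFA_\lambda$}\label{sec:model}

As usual, we view the problem as a metrical service system: a single point moves in $\MM=\XX\times\YY$, with distance $d=d^\XX+d^\YY$, from an origin $\OO$, and request $t$ is the set
\[r_t=(\{x_t\}\times\YY)\cup(\XX\times\{y_t\}).\]
Write $(t,u]$ for the set of times $\{t+1,\dots,u\}$. A \emph{path for $(t,u]$} is a sequence of points $Q(t),\dots,Q(u)$ with $Q(\tau)\in r_\tau$ for all $\tau\in(t,u]$. Its step $\tau$ costs $d(Q(\tau-1),Q(\tau))$, and $\cost(Q)$ is the total over its steps. Thus $\Opt$ is the least cost of a path for $(0,T]$ from $\OO$.

\begin{definition}
The \emph{work function} at time $t$ is
\[W_t(z)=\min\{\cost(Q)+d(Q(t),z): Q\text{ is a path for $(0,t]$ from }\OO\}.\]
For $0<\lambda<1$, the algorithm $\WFA_\lambda$ starts at $s_0=\OO$ and at time $t$ moves to any point $s_t$ that minimizes $W_t(z)+\lambda d(s_{t-1},z)$ over $z\in\MM$.
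\end{definition}

Both minima exist. By the triangle inequality, it suffices to consider paths in which every step either stands still or moves one server to its requested point, and there are finitely many of these. For each such path $Q$, the function $\cost(Q)+d(Q(t),z)+\lambda d(s_{t-1},z)$ has the unique minimizer $z=Q(t)$, because $\lambda<1$. This also shows that, however ties are broken,
\begin{equation}\label{eq:end}
s_t\text{ is the endpoint of a path for $(0,t]$ from $\OO$ of cost }W_t(s_t).
\end{equation}
In particular, $s_t\in r_t$.

\subsection{Paper outline and proof sketch}

Sections~\ref{sec:prelim} and~\ref{sec:two} contain the complete proof for two servers. Section~\ref{sec:k} treats $k$ servers and is not needed for it. Section~\ref{sec:notes} lists open problems.

To each time $u$ we attach a cheapest offline path $P_u$ that leads to the position of the algorithm just before request $u$. The proof then has three steps.
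\begin{enumerate}
\item No final segment of $P_u$ has a much cheaper alternative that also serves request $u$, since the algorithm would have preferred the endpoint of that alternative (Lemma~\ref{lem:suffix}).
\item If the algorithm pays much more than $\Opt$, then seven of these paths form a \emph{chain}. Roughly, each path in a chain faces a stretch of requests that is expensive from its own position but cheap for its predecessors (Lemmas~\ref{lem:chain} and~\ref{lem:sum}).
\item With two servers there is no such chain. Four of the seven paths would share the position of one server, and three of them would supply a cheap route for the fourth (Lemma~\ref{lem:seven}).
\end{enumerate}

Several ideas come from earlier work. Lemma~\ref{lem:ext} is the extended cost argument of Chrobak and Larmore~\cite{CL}, as used for $\WFA_\lambda$ in~\cite{Bu,Sit}. Lemma~\ref{lem:suffix} is a version, for whole paths, of the fact that slack grows at rate $1-\lambda$ under domination~\cite{Sit}. Potentials that give decreasing weights to a few offline solutions occur in~\cite{Bu,SS,Sit}. The idea behind Lemma~\ref{lem:seven}, that a few cheap and well separated solutions of the same two-server sequence constrain the other solutions, goes back to~\cite{SSP,SS}. The main new ingredient is the potential of step~2, which is defined on sets of times and runs backwards. No result of these papers is assumed.

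\section{Preliminaries}\label{sec:prelim}

Fix $0<\lambda<1$, the requests, and a run $s_0,\dots,s_T$ of $\WFA_\lambda$. Its cost is $\Alg=\sum_t d(s_{t-1},s_t)$.

\subsection{The extended cost}

We need the extended cost only at the actual position of the algorithm, so we define
\[\nabla_t=W_t(s_t)+\lambda d(s_{t-1},s_t)-W_{t-1}(s_{t-1}).\]

\begin{lemma}\label{lem:ext}
We have $\nabla_t\ge0$ for all $t$, and $\lambda\Alg\le\sum_t\nabla_t$. (Needed throughout.)
\end{lemma}
\begin{proof}
The choice of $s_t$ and the triangle inequality give
\begin{equation}\label{eq:stable}
W_t(s_t)\le W_t(z)+\lambda d(s_t,z)\qquad\text{for all }z\in\MM,
\end{equation}
and this is trivially true for $t=0$. Applying it at time $t-1$ with $z=s_t$, and using $W_{t-1}\le W_t$, we get $\nabla_t\ge0$. The sum telescopes to $\sum_t\nabla_t=\lambda\Alg+W_T(s_T)$.
\end{proof}

\subsection{The offline paths}

For $1\le u\le T$, use~\eqref{eq:end} to choose a path $P_u$ for $(0,u-1]$ from $\OO$ to $s_{u-1}$ of cost $W_{u-1}(s_{u-1})$. We list the costs of its steps and append $\nabla_u$ as a last entry:
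\[
\delta_u(\tau)=\begin{cases}\text{the cost of step $\tau$ of $P_u$}&\text{if }1\le\tau<u,\\ \nabla_u&\text{if }\tau=u,\end{cases}
\qquad\quad
\ell_u(t)=\sum_{\tau\in(t,u]}\delta_u(\tau).
\]

\begin{lemma}\label{lem:suffix}
Let $0\le t<u$. Every path for $(t,u]$ from $P_u(t)$ costs at least $\frac{1-\lambda}{2}\,\ell_u(t)$. In particular, $\ell_u(0)\le\frac{2}{1-\lambda}\Opt$. (Needed for Lemmas~\ref{lem:chain} and~\ref{lem:sum}.)
\end{lemma}
\begin{proof}
Let the path have cost $q$ and endpoint $z$, and let $a$ be the cost of $P_u$ after time $t$. Following $P_u$ until time $t$ and then the given path shows that $W_u(z)\le W_{u-1}(s_{u-1})-a+q$. Also $d(s_{u-1},z)\le a+q$. Since the algorithm could have chosen $z$,
\[\nabla_u\le W_u(z)+\lambda d(s_{u-1},z)-W_{u-1}(s_{u-1})\le(1+\lambda)q-(1-\lambda)a.\]
Hence $2q\ge(1-\lambda)(a+\nabla_u)=(1-\lambda)\ell_u(t)$. For the last claim, take $t=0$ and the first $u$ steps of an optimal solution.
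\end{proof}

\section{The generalized 2-server problem}\label{sec:two}

\begin{theorem}\label{th:two}
For the generalized 2-server problem on any two metric spaces, and for any $0<\lambda<1$, the cost of $\WFA_\lambda$ satisfies
\[\Alg\le\frac1\lambda\Bigl(\frac{14}{1-\lambda}\Bigr)^{7}\Opt.\]
\end{theorem}

\subsection{The potential function}

Fix an integer $n\ge2$ and a real $K\ge1$, and put
\[\eps=\frac{1-\lambda}{\max\{2n,4K\}}.\]
For Theorem~\ref{th:two} we take $n=7$ and $K=2$. For a set of times $U$, let $N_U(\tau)$ be the number of $u\in U$ with $u\ge\tau$. For $0\le t\le T$, define the \emph{score} of $U\subseteq(t,T]$ and the potential by
\[
S_t(U)=\sum_{u\in U}\ \sum_{\tau\in(t,u]}\eps^{N_U(\tau)}\,\delta_u(\tau),
\qquad
\Phi_t=\max_{U\subseteq(t,T],\ |U|\le n}S_t(U).
\]
Each $u\in U$ contributes its own terms, but it also multiplies all other terms up to time $u$ by $\eps$. So $u$ is worth including only if its terms are large compared with the others in that period. This leads to the following structure.

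\begin{definition}\label{def:chain}
Let $1\le t<u_n<\dots<u_1\le T$, and write $Q_j=P_{u_j}$ and $p_j=Q_j(t)$. These times form an \emph{$(n,K)$-chain} if there are numbers $B_1\ge\dots\ge B_n\ge0$ such that, for every $j$,
\begin{enumerate}
\item[(a)] the paths $Q_1,\dots,Q_{j-1}$ together cost at most $B_j$ during $(t,u_j]$, and
\item[(b)] every path for $(t,u_j]$ from $p_j$ costs more than $KB_j$.
\end{enumerate}
\end{definition}

If $i<j$, then $Q_i$ is defined until time $u_i-1\ge u_j$. Starting at $p_j$ and then following $Q_i$ gives a path for $(t,u_j]$ of cost at most $d(p_i,p_j)+B_j$. So in any chain
\begin{equation}\label{eq:far}
d(p_i,p_j)>(K-1)B_j\qquad\text{for all }i<j.
\end{equation}

\subsection{Properties of the potential function}

\begin{lemma}\label{lem:chain}
Let $t\ge1$, and let $U$ be a smallest set that attains $\Phi_t$. If $|U|=n$, then $t$ and the elements of $U$ form an $(n,K)$-chain. (Needed for Lemma~\ref{lem:sum}.)
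\end{lemma}
\begin{proof}
Let $U=\{u_1>\dots>u_n\}$ and $u_{n+1}=t$. Call $(u_{j+1},u_j]$ \emph{period $j$}; in this period $N_U=j$. Let $b_j$ be the total cost of $Q_1,\dots,Q_{j-1}$ in period $j$, and put $B_j=b_j+\dots+b_n$. These numbers are nonincreasing. They satisfy~(a) because $(t,u_j]$ consists of the periods $j,\dots,n$.

For~(b), write the sum of the terms of $u_j$ in $S_t(U)$ as $\eps^jv_j$, and put $v_{n+1}=0$. Since $N_U\ge j$ on $(t,u_j]$, we have $v_j\le\ell_{u_j}(t)$.

Now remove $u_j$ from $U$. The score loses $\eps^jv_j$, all remaining terms with $\tau\le u_j$ are multiplied by $1/\eps$, and nothing else changes. The multiplied terms include those of $u_1,\dots,u_{j-1}$ in period $j$, with sum $\eps^jb_j$, and all those of $u_{j+1}$, with sum $\eps^{j+1}v_{j+1}$. By the choice of $U$, the score strictly decreases. Hence $(1/\eps-1)(\eps^jb_j+\eps^{j+1}v_{j+1})<\eps^jv_j$, that is,
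\[\eps v_j>(1-\eps)(b_j+\eps v_{j+1}).\]
Iterating this inequality and using $(1-\eps)^n\ge1-n\eps\ge\frac12$, we obtain
\[\eps v_j>\sum_{i=j}^n(1-\eps)^{i-j+1}b_i\ge\frac{B_j}{2}.\]
By Lemma~\ref{lem:suffix}, every path for $(t,u_j]$ from $p_j$ therefore costs at least $\frac{1-\lambda}{2}v_j>\frac{1-\lambda}{4\eps}B_j\ge KB_j$.
\end{proof}

\begin{lemma}\label{lem:sum}
If there is no $(n,K)$-chain, then $\sum_t\nabla_t\le\eps^{-n}\Opt$. (Needed for Theorem~\ref{th:two} and Lemma~\ref{lem:ramsey}.)
\end{lemma}
\begin{proof}
Let $t\ge1$. By Lemma~\ref{lem:chain}, $\Phi_t=S_t(U)$ for some $U$ with $|U|<n$. Adding $t$ to $U$ does not change $N_U(\tau)$ for $\tau>t$. So $S_{t-1}(U\cup\{t\})$ contains all terms of $S_t(U)$, as well as the term $\eps^{|U|+1}\nabla_t$. As all terms are nonnegative,
\[\Phi_{t-1}\ge\Phi_t+\eps^n\nabla_t.\]
Since $\Phi_T=0$, this gives $\eps^n\sum_t\nabla_t\le\Phi_0$. Finally, the $j$th largest element $u$ of any set $U$ contributes at most $\eps^j\ell_u(0)$ to $S_0(U)$. By Lemma~\ref{lem:suffix},
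\[\Phi_0\le(\eps+\eps^2+\cdots)\,\frac{2}{1-\lambda}\Opt\le\frac{4\eps}{1-\lambda}\Opt\le\Opt.\qedhere\]
\end{proof}

\subsection{The potential applied to two servers}

\begin{lemma}\label{lem:seven}
With two servers there is no $(7,2)$-chain. (Needed for Theorem~\ref{th:two}.)
\end{lemma}
\begin{proof}
Suppose there is one. All seven points $p_i$ lie in $r_t$, so by symmetry we may assume that four of them have $\YY$-coordinate $y_t$. Let $j$ be the largest of their four indices, and let $J$ be the set of the other three.

For $i<i'$ in $J$, inequality~\eqref{eq:far} gives
\[d^\XX(p_i,p_{i'})=d(p_i,p_{i'})>B_{i'}\ge B_j.\]
By~(a), the three paths $Q_i$, $i\in J$, together move at most $B_j$ during $(t,u_j]$. So their $\XX$-servers are at three different points at each time $\tau=t,\dots,u_j$. At most one of these points is $x_\tau$, so at least two of the three paths have their $\YY$-server at $y_\tau$.

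Any two such pairs of paths intersect. Hence, for each $\tau\in(t,u_j]$, one of the three paths takes its $\YY$-server from $y_{\tau-1}$ to $y_\tau$ in step $\tau$. It follows that
\[\sum_{\tau\in(t,u_j]}d^\YY(y_{\tau-1},y_\tau)\le B_j.\]
Since $p_j$ has $\YY$-coordinate $y_t$, the left side is the cost of serving $(t,u_j]$ from $p_j$ with the $\YY$-server alone. This contradicts~(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:two}]
Take $n=7$ and $K=2$, so that $\eps=(1-\lambda)/14$. Lemmas~\ref{lem:ext}, \ref{lem:sum} and~\ref{lem:seven} give $\lambda\Alg\le\sum_t\nabla_t\le\eps^{-7}\Opt$.
\end{proof}

\section{The generalized $k$-server problem}\label{sec:k}

Now let $\MM=\XX_1\times\dots\times\XX_k$ with $d=d^1+\dots+d^k$. The request $r_t$ is the set of points that agree with a given point in at least one coordinate.

\begin{theorem}\label{th:k}
For every $k\ge1$ and $0<\lambda<1$ there is a constant $f(k,\lambda)$ such that $\WFA_\lambda$ is $f(k,\lambda)$-competitive for the generalized $k$-server problem on any $k$ metric spaces.
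\end{theorem}

The proof of Lemma~\ref{lem:seven} combined three trajectories of the $\YY$-server, each of which may miss requests, into one that misses none. In general, the theorem for fewer servers will do this for us, provided that we prove it for a slightly larger class of instances.

\subsection{Adding penalties}

Give each request $r_\tau$ a penalty $\pi_\tau\in[0,\infty]$. A path may now be any sequence of points. It \emph{misses} $r_\tau$ if $Q(\tau)\notin r_\tau$, and in that case $\pi_\tau$ is added to the cost of step $\tau$. Its \emph{length} is its cost without penalties. The original problem is the case in which all penalties are infinite.

Define $\Opt$, $W_t$, $s_t$, $\nabla_t$, $P_u$ and chains as before, with the new costs, and let $\Alg$ still denote the distance traveled by the algorithm. Statements~\eqref{eq:end}--\eqref{eq:far} and Lemmas~\ref{lem:ext}--\ref{lem:sum} hold with the same proofs. Indeed, those proofs use only that the cost of a step is its length plus a nonnegative charge determined by the time and the endpoint, and that finitely many paths determine $W_t$. The latter remains true: where a path misses a request we can stand still, and elsewhere we can move only a server that serves it.

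Fix $\lambda$. Say that $C\ge1$ is \emph{valid for $k$} if $\sum_t\nabla_t\le C\cdot\Opt$ for every run of $\WFA_\lambda$ on every instance with $k$ servers and penalties.

\begin{lemma}\label{lem:combine}
Let $C$ be valid for $h\ge1$, let $k\ge1$, and let $m\ge2kC$. Consider a request sequence for $h$ servers and $m$ paths from a common point, each of length at most $D$. If every request is missed by at most $k$ of these paths, then some path from that point misses no request and has length at most $2CD/\lambda$. (Needed for Lemma~\ref{lem:ramsey}.)
\end{lemma}
\begin{proof}
We run $\WFA_\lambda$ from the common point, choosing the penalties as we go. At time $t$, let $W_t^\infty$ be the work function that would result from $\pi_t=\infty$. Let $s_t\in r_t$ be a move of the algorithm in that case, and set
\[\pi_t=W_t^\infty(s_t)+\lambda d(s_{t-1},s_t)-W_{t-1}(s_{t-1}).\]
This is finite, and it is nonnegative by Lemma~\ref{lem:ext}. With this penalty, the work function is $W_t=\min\{W_t^\infty,\,W_{t-1}+\pi_t\}$. For every $z$ we have
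\[W_t(z)+\lambda d(s_{t-1},z)\ge W_{t-1}(s_{t-1})+\pi_t,\]
by the choice of $s_t$ for the first term of the minimum and by~\eqref{eq:stable} for the second. Equality holds at $z=s_t$. So $s_t$ is still a legal move, and $\nabla_t=\pi_t$.

The resulting run misses no request. Let $\Pi=\sum_t\pi_t=\sum_t\nabla_t$. The $m$ given paths together pay at most $k\Pi$ in penalties, so one of them costs at most $D+k\Pi/m$. Hence
\[\Pi\le C(D+k\Pi/m)\le CD+\Pi/2.\]
By Lemma~\ref{lem:ext}, the run has length at most $\Pi/\lambda\le2CD/\lambda$.
\end{proof}

\subsection{Excluding long chains}

We use Ramsey's theorem~\cite{Ra}: for all positive integers $q,m$ there is an $n$ such that every coloring of the pairs of an $n$-element set with $q$ colors has $m+1$ elements whose pairs all have the same color.

\begin{lemma}\label{lem:ramsey}
For every $k\ge1$, some constant is valid for $k$. (Needed for Theorem~\ref{th:k}.)
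\end{lemma}
\begin{proof}
By induction, let $C$ be valid for $1,\dots,k-1$; take $C=1$ if $k=1$. Put $m=\lceil2kC\rceil$ and $K=1+2kC/\lambda$, and take $n$ from Ramsey's theorem with $q=2^k$. By Lemma~\ref{lem:sum}, it suffices to show that there is no $(n,K)$-chain.

Suppose there is one. Color each pair $i<j$ by the set of coordinates
\[\{c: d^c(p_i,p_j)\le B_j\}.\]
Take $m+1$ indices whose pairs all have the same color $I$. Let $j$ be the largest of them, and let $J$ be the set of the other $m$. By~\eqref{eq:far} and $K-1\ge k$, we have $|I|\le k-1$.

Discard each request in $(t,u_j]$ that is missed by some $Q_i$ with $i\in J$. By~(a), the discarded requests have total penalty at most $B_j$. Some request remains, since otherwise standing still at $p_j$ would contradict~(b).

For $c\notin I$ and $i<i'$ in $J$ we have $d^c(p_i,p_{i'})>B_{i'}\ge B_j$. By~(a), the $m$ paths $Q_i$, $i\in J$, therefore have server $c$ at distinct points throughout $(t,u_j]$. So each remaining request is served by a server in $I$ in all but at most $k$ of these paths. As $m>k$, this also shows that $I\neq\emptyset$.

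Restrict the $m$ paths to the coordinates in $I$ and to the remaining requests, and let them all start at the projection of $p_j$. Each then has length at most $|I|B_j+B_j\le kB_j$. By Lemma~\ref{lem:combine}, the servers in $I$ can serve all remaining requests from $p_j$ while moving at most $2CkB_j/\lambda$. Standing still at the discarded requests adds at most $B_j$ in penalties. The total is at most $KB_j$, which contradicts~(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:k}]
Apply Lemmas~\ref{lem:ext} and~\ref{lem:ramsey} with all penalties infinite.
\end{proof}

\section{Notes and open problems}\label{sec:notes}

Lemmas~\ref{lem:ext}--\ref{lem:sum} hold for every metrical service system in which the minima of Section~\ref{sec:model} are attained. To prove that $\WFA_\lambda$ is competitive for such a system, it is enough to bound the length of chains. For example, if every request has at most $k$ points, then~\eqref{eq:far} excludes a $(k+1,1)$-chain, because the points $p_j\in r_t$ would all be distinct. This gives a finite ratio for every $0<\lambda<1$, although a weaker one than Burley~\cite{Bu} obtains for a well chosen $\lambda$.

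We have not tried to optimize the constants, and several questions remain.

\begin{itemize}
\item[$\diamond$] The bound of Theorem~\ref{th:two} is very far from the lower bound $6+\sqrt{17}$. What is the true ratio of $\WFA_\lambda$ for two servers, and which $\lambda$ is best?
\item[$\diamond$] For fixed $\lambda$, the proof of Theorem~\ref{th:k} gives a tower of exponentials of height $O(k)$. Does a doubly exponential bound hold, as it does on weighted uniform metrics~\cite{BEKN}?
\item[$\diamond$] Which other natural metrical service systems have chains of bounded length?
\end{itemize}

\end{document}
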